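\documentclass[12pt]{amsart}
\usepackage{a4wide, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Uniformly bounded orthonormal bases on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spaces of holomorphic sections of the powers of a positive, or merely big, line bundle over a compact complex manifold have uniformly bounded orthonormal bases. For homogeneous polynomials in $\C^m$ our bound is $C\sqrt{m\log m}$ in every degree, which is optimal up to the factor $\sqrt{\log m}$. On any compact Riemannian manifold, the span of the Laplace eigenfunctions of frequency at most $\lambda$ has an orthonormal basis bounded by $1+o(1)$, which is optimal. The same holds for spectral windows whose width is a power of $\log\lambda$.
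\end{abstract}

\maketitle

\section{Introduction}

Ryll and Wojtaszczyk \cite{RW83} found, in each degree, a homogeneous holomorphic polynomial in $\C^m$ whose supremum on the unit sphere is comparable to its $L^2$ norm, with a constant independent of the degree. Rudin \cite{Rud86} asked whether a whole orthonormal basis can be made of such polynomials. Bourgain showed that it can for $m=2$ and $m=3$, see \cite{Bou85,Bou16}. The problem was recently solved in all dimensions by Gon\c{c}alves, Ferreira and Radziwi\l\l{} \cite{GFR26} and by Wang, Zhang and Zhu \cite{WZZ26}, by means of quadratic exponential sums. The bound in \cite{WZZ26} is $\exp(\frac12 m\log m+O(m))$.

Homogeneous polynomials are the sections of the powers of the hyperplane bundle, so the question makes sense for the spaces $H^0(M,L^k)$ attached to any positive line bundle over a compact K\"ahler manifold. Here Shiffman \cite{Shi15} obtained bounded orthonormal systems that fill a fixed proportion of the dimension. Marzo and Ortega-Cerd\`a \cite{MOC15} used Fekete points to raise the proportion to $1-\varepsilon$, with a bound depending on $\varepsilon$. They singled out a complete basis as the final goal, and explained why their method cannot reach it. As far as we know, theirs has remained the best result for a general line bundle. We obtain complete bases, and we only need $L$ to be big. In Rudin's problem we lower the bound to $C\sqrt{m\log m}$, and we show that it cannot be smaller than $c\sqrt m$.

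The second result of \cite{MOC15} gives the proportion $1-\varepsilon$ for the span of the first eigenfunctions of a compact two-point homogeneous space. On round spheres complete bounded bases are now known. He, Wang, Zhang and Zhu \cite{HWZZ26} construct them in each eigenspace of $\mathbb S^m$, $m\ge3$. Dai and Ran \cite{DR26} do so for single eigenspaces when $m$ is odd and for sums of two eigenspaces when $m$ is even, and hence for the polynomials of degree at most $k$ on every sphere. We treat all compact Riemannian manifolds, and our bound tends to $1$, the least possible value. This constant appears to be new for spherical polynomials as well.

The main tool is a statement about Hilbert spaces, Theorem \ref{abstract}: for any Bessel family there is an orthonormal basis whose inner products with the family are all small. Finding one such vector is the subject of the theorems of Spencer \cite{Spe85} and Gluskin \cite{Glu89}; see Kashin \cite{Kas85} for related work on homogeneous polynomials. We choose the vectors one at a time, using a logarithmic variant of a theorem of Ball and Prodromou \cite{BP09}. Exponential weights guide the choices so that, when most of the basis has been built, every member of the family has a small projection on the remaining subspace. That subspace is handled by induction and absorbed in the manner of Olevskii \cite{Ole75}, as was also done in \cite{Bou16}.

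To reach the constant $1$ we fill almost all of the space with waves of nearly constant modulus on small cubes. We mix them by Fourier matrices, as in \cite{Shi15,MOC15}, and we apply Theorem \ref{abstract} to what is left. The plan of completing a localized system whose complement has a small reproducing kernel also appears in \cite{HWZZ26,DR26}, with Gaussian beams on spheres.

Two questions are not settled here. We do not know whether the factor $\sqrt{\log m}$ is needed in Rudin's problem. Also, our spectral windows cannot have bounded width, so the problem of Toth and Zelditch \cite{TZ02} on single eigenspaces of $\mathbb S^2$ remains open.

\section{Main results}

All manifolds are compact, connected and without boundary. The $L^2$ norms are taken with respect to a smooth positive volume form $dV$ of total mass one. A line bundle $L$ over a manifold of complex dimension $m$ is big if $\dim H^0(M,L^k)\ge ck^m$ for some $c>0$ and all large $k$. Positive line bundles are big.

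\begin{theorem}\label{complex}
Let $L$ be a big holomorphic line bundle, with any smooth Hermitian metric, over a compact complex manifold $M$ of dimension $m$.
\begin{enumerate}
\item There is a constant $C_{M,L}$ such that each $H^0(M,L^k)$, $k\ge1$, has an orthonormal basis $\{s^k_j\}$ with $\|s_j^k\|_\infty\le C_{M,L}$.
\item Suppose that the curvature form $\omega$ is positive and that $dV$ is a constant multiple of $\omega^m$. For $k$ large enough the basis can be chosen with
\[
\|s_j^k\|_\infty\le C\sqrt{m\log(m+1)},
\]
where $C$ is absolute, while $\|s\|_\infty\ge e^{-1}\sqrt m\,\|s\|_2$ for all $s\in H^0(M,L^k)$.
\end{enumerate}
\end{theorem}

Bigness cannot simply be dropped: (1) fails for the trivial bundle with a weight that has a unique minimum point. For the space $H_k(\mathbb B_m)$ of homogeneous polynomials of degree $k$ in $\C^m$, with the norms taken on the unit sphere, no restriction on $k$ is needed in (2).

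\begin{corollary}\label{rudin}
There is an absolute constant $C$ such that, for all $m\ge2$ and $k\ge1$, the space $H_k(\mathbb B_m)$ has an orthonormal basis $\{p_j^k\}$ with
\[
\|p^k_j\|_\infty\le C\sqrt{m\log(1+\min(m,k))}.
\]
Every $p\in H_k(\mathbb B_m)$ satisfies $\|p\|_\infty\ge e^{-1}\sqrt{m-1}\,\|p\|_2$.
\end{corollary}

For $k\le m$ a random basis already gives this upper bound. The point is that it stops growing with $k$.

Now let $M$ be a compact Riemannian manifold of dimension $m\ge2$, and let $dV$ be its normalized volume. Let $\{\phi_j\}$ be a real orthonormal basis of $L^2(M)$ with $-\Delta\phi_j=\lambda_j^2\phi_j$, $\lambda_j\ge0$. We put
\[
E_{\lambda,w}=\operatorname{span}_{\C}\{\phi_j:\lambda-w\le\lambda_j\le\lambda\},\qquad E_\lambda=E_{\lambda,\lambda}.
\]
On $\mathbb S^m$ the polynomials of degree at most $k$ form the space $E_\lambda$ with $\lambda^2=k(k+m-1)$.

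\begin{theorem}\label{real}
There are constants $c=c(m)>0$ and $C_M$ with the following properties for all $\lambda\ge3$.
\begin{enumerate}
\item The space $E_\lambda$ has an orthonormal basis of real functions bounded by $C_M$.
\item If $(\log\lambda)^{1/c}\le w\le\lambda$, then $E_{\lambda,w}$ has an orthonormal basis $\{s_j\}$ with
\[
\|s_j\|_\infty\le1+C_Mw^{-c}.
\]
In particular, $E_\lambda$ has an orthonormal basis bounded by $1+C_M\lambda^{-c}$.
\end{enumerate}
\end{theorem}

Since $\|s\|_\infty\ge\|s\|_2$, the constant $1$ cannot be lowered. All three results rest on the next one.

\begin{theorem}\label{abstract}
Let $H$ be a real or complex Hilbert space of dimension $n$, let $a,b>0$, and let $\{v_j\}\subset H$ be a finite family such that
\[
\|v_j\|^2\le a\quad\text{for all }j,\qquad \sum_j|\langle x,v_j\rangle|^2\le b\|x\|^2\quad\text{for all }x\in H.
\]
Then $H$ has an orthonormal basis $\{u_i\}$ such that, with $C$ an absolute constant,
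\[
|\langle u_i,v_j\rangle|^2\le C\,\frac an\log\Big(e+\frac ba\Big)\quad\text{for all }i,j.
\]
\end{theorem}

For instance, every $n$-dimensional subspace of $\R^N$ has an orthonormal basis whose coordinates are all $O(n^{-1/2})$. The logarithm is sharp. Indeed, take $H=\R^d\oplus\dots\oplus\R^d$, and let the $v_j$ run over a $\frac12$-net, with at most $5^d$ points, of the unit sphere of each summand. Then $a=1$ and $b=5^d$ are admissible, and $\max_j|\langle u,v_j\rangle|^2\ge d/(4n)$ for every unit vector $u$.

To prove Theorem \ref{abstract} we may rescale, and increase $b$ if necessary, so that
\begin{equation}\label{bessel}
\|v_j\|\le1,\qquad\sum_j|\langle x,v_j\rangle|^2\le B\|x\|^2,\qquad B\ge1.
\end{equation}
We write $\Lambda=\log(eB)$. Condition \eqref{bessel} is preserved when the $v_j$ are projected onto a subspace, and it implies $\sum_j\|v_j\|^2\le Bn$. Until the end of the proof of Theorem \ref{abstract} all constants are absolute.

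The first lemma is our substitute for the theorem of \cite{BP09}, which would give $\sqrt B$ in place of $\sqrt\Lambda$. Its proof is the Cram\'er--Rao argument. Densities with small Fisher information on convex sets are also used in recent work on discrepancy, see \cite{AS26}.

\begin{lemma}\label{measure}
Assume \eqref{bessel} in a space $F$ of dimension $r$. There is a random vector $X\in F$ such that $|\langle X,v_j\rangle|\le C_1\sqrt\Lambda$ for all $j$, and
\[
\E\|X\|^2\le r,\qquad \E|\langle X,u\rangle|^2\ge\tfrac12\quad\text{for every unit vector }u\in F.
\]
\end{lemma}

\begin{proof}
Suppose first that $F$ is real. For $t\ge1$ let $\psi(y)=\big(1-(|y|-t)_+^3\big)_+^3$. This function is even and $C^2$, equals $1$ on $[-t,t]$, and vanishes for $|y|\ge t+1$. On $(-t-1,t+1)$ we have $\psi=e^{-\beta}$ with $\beta$ convex. The integral $\int\beta''\psi=\int(\psi')^2/\psi$ is finite and independent of $t$. Let $X$ have the density
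\[
p(x)=Z^{-1}e^{-\|x\|^2/2}\prod_j\psi(\langle x,v_j\rangle),
\]
and write $p=e^{-U}$ on $\{p>0\}$. The variables $Y_j=\langle X,v_j\rangle$ satisfy $|Y_j|\le t+1$.

Let $v_j\neq0$. Marginals of log-concave functions are log-concave \cite{Pre73}, and $\|v_j\|\le1$. Hence $Y_j$ has a density $\psi(y)e^{-y^2/2}h(y)$ with $h$ even and log-concave, and thus nonincreasing on $[0,\infty)$. In particular $h(t)\int_{-1}^1e^{-y^2/2}dy\le1$. As $\beta''$ vanishes on $[-t,t]$,
\[
\E\beta''(Y_j)\le h(t)e^{-t^2/2}\int\beta''\psi\le Ce^{-t^2/2}\le1/B,
\]
if we take for $t$ a large constant times $\sqrt\Lambda$.

The function $p$ is $C^2$ on $F$. It decays rapidly and vanishes outside $\{p>0\}$, together with its first two derivatives. For a unit vector $u$, the identity $\int\partial_u^2p=0$ gives
\[
\E(\partial_uU)^2=\E\,\partial_u^2U=1+\sum_j\langle u,v_j\rangle^2\,\E\beta''(Y_j)\le2.
\]
Integration by parts gives $\E[\langle X,u\rangle\partial_uU]=1$, so $\E\langle X,u\rangle^2\ge\frac12$ by Cauchy--Schwarz. Summing the last identity over an orthonormal basis, we get
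\[
r=\E\|X\|^2+\sum_j\E[Y_j\beta'(Y_j)]\ge\E\|X\|^2.
\]

If $F$ is complex, the vectors $v_j$ and $iv_j$ together satisfy \eqref{bessel} in the underlying real space. We apply the real case there and divide the resulting vector by $\sqrt2$.
\end{proof}

\begin{lemma}\label{onevector}
Assume \eqref{bessel} in a space $F$ of dimension $r\ge1$, and let $A$ be a positive semidefinite operator on $F$. There is a unit vector $u\in F$ with
\[
|\langle u,v_j\rangle|^2\le\frac{C_2\Lambda}r\quad\text{for all }j,\qquad\langle Au,u\rangle\ge\frac{\tr A}{5r}.
\]
\end{lemma}

\begin{proof}
We may assume $\tr A=r$; if $A=0$ we replace it by the identity. By Lemma \ref{measure}, $\E[\langle AX,X\rangle-\frac14\|X\|^2]\ge r/4$. So some value $x$ of $X$ satisfies $\langle Ax,x\rangle\ge(\|x\|^2+r)/4$. If $\|x\|^2\ge r/8$ we take $u=x/\|x\|$.

Otherwise, since $\E\|X\|^2\ge r/2$, we can shrink a value of $X$ to a vector $y$ with $\|y\|^2=r/2$. We choose its sign so that $\operatorname{Re}\langle Ax,y\rangle\ge0$. Then $z=x+y$ satisfies
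\[
r/8\le\|z\|^2\le9r/8,\qquad \langle Az,z\rangle\ge r/4,\qquad|\langle z,v_j\rangle|\le2C_1\sqrt\Lambda,
\]
and we take $u=z/\|z\|$.
\end{proof}

The freedom to choose $A$ lets us shorten all the $v_j$ at once.

\begin{lemma}\label{greedy}
There are integers $n_0\ge q\ge2$ with the following property. Assume \eqref{bessel} in a space $H$ of dimension $n\ge\max(B,n_0)$, and let $n'=\lfloor n/q\rfloor$. There are $n-n'$ orthonormal vectors $u_i$ with
\[
|\langle u_i,v_j\rangle|^2\le C_2q\Lambda/n,
\]
such that the projection $P$ onto their orthogonal complement satisfies $\|Pv_j\|^2\le\frac1{50}$ for all $j$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1/50$, fix $q$ with $\varepsilon\log(q/2)\ge20$, and let $\theta=n/(C_2q\Lambda)$. We define subspaces $H=F_n\supset F_{n-1}\supset\dots\supset F_{n'}$ with $\dim F_r=r$. Given $F_r$, with orthogonal projection $P_r$, set
\[
d_j=\|P_rv_j\|^2,\qquad\Psi_r=\sum_{d_j>\varepsilon}e^{\theta d_j},\qquad A=\sum_{d_j>\varepsilon}e^{\theta d_j}\langle\,\cdot\,,P_rv_j\rangle P_rv_j.
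\]
Then $\tr A\ge\varepsilon\Psi_r$. If $r>n'$, we apply Lemma \ref{onevector} in $F_r$ to $A$ and the vectors $P_rv_j$. We add the resulting vector $u$ to our system and let $F_{r-1}=F_r\cap u^\perp$.

This step decreases $d_j$ by $y_j=|\langle u,v_j\rangle|^2$, and $y_j\le1/\theta$ because $r>n/q$. Since $e^{-y}\le1-y/2$ on $[0,1]$,
\[
\Psi_{r-1}\le\sum_{d_j>\varepsilon}e^{\theta d_j}\Big(1-\frac{\theta y_j}2\Big)=\Psi_r-\frac\theta2\langle Au,u\rangle\le\Psi_r\exp\Big(-\frac{\theta\varepsilon}{10r}\Big).
\]
Now $\Psi_n\le Bne^\theta/\varepsilon$ and $\sum_{n'<r\le n}1/r\ge\log\frac{n+1}{n'+1}\ge\log(q/2)$. Using $B\le n$ we obtain
\[
\Psi_{n'}\le50Bne^{-\theta}\le50n^2\exp\Big(-\frac n{C_2q\log(en)}\Big)<1
\]
if $n_0$ is large. Each term of $\Psi_{n'}$ is at least $1$, so this sum is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
We show by induction on $n$, for all $B$ simultaneously, that \eqref{bessel} gives a basis with $|\langle u_i,v_j\rangle|\le C_3\sqrt{\Lambda/n}$.

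Suppose that $n<\max(B,n_0)$. If $u$ is uniformly distributed on the unit sphere and $t^2\ge2$, the usual estimate for spherical caps gives
\[
\mathbb P\big(|\langle u,v_j\rangle|>t/\sqrt n\big)\le3e^{-t^2/(2\|v_j\|^2)}\le3\|v_j\|^2e^{-t^2/2}.
\]
So a random orthonormal basis violates the bound $t/\sqrt n$ with probability at most $3Bn^2e^{-t^2/2}$. It suffices to take $t^2=2\log(4n_0^2B^3)\le C\Lambda$.

Suppose now that $n\ge\max(B,n_0)$, and apply Lemma \ref{greedy}. The vectors $\sqrt{50}Pv_j$ satisfy \eqref{bessel} in $PH$ with the constant $50B$, and $\log(50eB)\le5\Lambda$. By induction, $PH$ has an orthonormal basis $g_1,\dots,g_{n'}$ with
\[
|\langle g_l,v_j\rangle|^2\le\frac{C_3^2\Lambda}{10n'}.
\]
Since $qn'\le n\le2qn'$, we can divide the $u_i$ and the $g_l$ into $n'$ groups, each with exactly one $g_l$ and with a number $d\in[q,2q]$ of elements. To each group we apply an orthogonal $d\times d$ matrix in which the column that multiplies $g_l$ has all its entries equal to $d^{-1/2}$. We get an orthonormal basis of $H$. By Cauchy--Schwarz, each of its elements $u$ satisfies
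\[
|\langle u,v_j\rangle|\le C_3\sqrt{\frac\Lambda{10qn'}}+\sqrt{2q}\sqrt{\frac{C_2q\Lambda}n}\le\Big(\frac{C_3}{\sqrt5}+q\sqrt{2C_2}\Big)\sqrt{\frac\Lambda n}.
\]
The induction closes if $C_3\ge2q\sqrt{2C_2}$.
\end{proof}

We will use the theorem in the following way. Let $E$ be an $n$-dimensional space of continuous functions or sections on $M$. Let $K_E(x)=\sum_i|e_i(x)|^2$, where $\{e_i\}$ is any orthonormal basis of $E$. Suppose that a finite set $\Z\subset M$ satisfies, for all $f\in E$,
\begin{equation}\label{sampling}
K_E\le a,\qquad\sum_{z\in\Z}|f(z)|^2\le b\|f\|_2^2,\qquad\|f\|_\infty\le6\max_{z\in\Z}|f(z)|.
\end{equation}
Take for the $v_j$ the vectors that represent evaluation at the points of $\Z$, in unit frames in the case of sections. Theorem \ref{abstract} gives an orthonormal basis $\{s_i\}$ of $E$ with
\begin{equation}\label{bound}
\|s_i\|_\infty^2\le C\,\frac an\log\Big(e+\frac ba\Big),\qquad C\text{ absolute}.
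\end{equation}

\begin{proof}[Proof of Theorem \ref{complex}]
Fix a Hermitian metric $g$ on $M$. Around each $x\in M$ take holomorphic coordinates $z$, centered and orthonormal at $x$, and a holomorphic frame $e_L$ with $|e_L|^2=e^{-\Phi}$. Multiplying the frame by the exponential of a holomorphic quadratic polynomial, we arrange that
\[
\Phi(z)=\sum\Phi_{i\bar j}z_i\bar z_j+O(|z|^3).
\]
By compactness these choices can be made with uniform bounds. Multiplying $g$ by a constant, we may assume $|\sum\Phi_{i\bar j}z_i\bar z_j|\le|z|^2$. In case (2) we take for $g$ the K\"ahler metric with $\sum\Phi_{i\bar j}z_i\bar z_j=|z|^2$.

Put $\zeta=\sqrt k\,z$ and $D_x(\rho)=\{|\zeta|<\rho\}$, and write a section as $s=f(\zeta)e_L^k$. For $k$ large and $\rho\le1$,
\begin{equation}\label{local}
e^{-1}|f|\le|s|\le e|f|\ \text{ on }D_x(1),\qquad B\Big(x,\frac\rho{2\sqrt k}\Big)\subset D_x(\rho)\subset B\Big(x,\frac{2\rho}{\sqrt k}\Big).
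\end{equation}
Let $\Z$ be a maximal $1/(16\sqrt k)$-separated set. If $|s|$ attains its maximum at $x$, the Schwarz lemma gives $|f(\zeta)-f(0)|\le(e+1)|\zeta|\|s\|_\infty$. Thus $|s|\ge\|s\|_\infty/(2e)$ on $D_x(1/8)$, and this set meets $\Z$. This proves the third condition in \eqref{sampling}.

For $k$ large, the Riemannian volume $dV_g$ is within a factor $2$ of Lebesgue measure in $z$ on $D_x(1)$. The sub-mean value inequality for $|f|^2$ then gives
\[
|s(x)|^2\le2e^2\,64^{2m}\,m!\,(k/\pi)^m\int_{D_x(1/64)}|s|^2dV_g.
\]
The sets $D_x(1/64)$, $x\in\Z$, are disjoint. Hence \eqref{sampling} holds for $E=H^0(M,L^k)$ with $a=b=O(k^m)$. Since $L$ is big, \eqref{bound} proves (1) for large $k$, and the finitely many other $k$ only affect the constant.

In case (2) we have $K_E(x)=(1+o(1))(k/\pi)^m\Vol_g(M)$ uniformly in $x$, see \cite{Zel98}, and $n=\dim E$ has the same asymptotics. So for large $k$ we can take $a=2n$ and $b=C^mm!\,n$ with $C$ absolute. Then \eqref{bound} is the upper estimate.

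For the lower estimate, we compute at the point $x$
\[
\frac1k\sum_j\frac{\partial^2|s|^2}{\partial z_j\partial\bar z_j}=\sum_j\Big|\frac{\partial f}{\partial\zeta_j}(0)\Big|^2-m|s(x)|^2\le e^2\|s\|_\infty^2-m|s(x)|^2.
\]
The inequality follows from \eqref{local} and Cauchy's estimate on complex lines through the origin. Since $g$ is K\"ahler, the left side is a constant multiple of $\Delta|s|^2(x)$, whose integral vanishes. Therefore $m\|s\|_2^2\le e^2\|s\|_\infty^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rudin}]
We repeat the argument on $\C\mathbb P^{m-1}$, with the distance $(1-|\langle x,y\rangle|^2)^{1/2}$ between the classes of unit vectors $x,y$. A ball of radius $r\le1$ has measure $r^{2(m-1)}$. For a unit vector $x$ and $\zeta\perp x$ we have $f(\zeta)=p(x+\zeta/\sqrt k)$ and $|s|=|f|(1+|\zeta|^2/k)^{-k/2}$, and $D_x(\rho)$ is the ball of radius $\rho/\sqrt{k+\rho^2}$. So \eqref{local} holds for every $k\ge1$. This gives the lower estimate and the third condition in \eqref{sampling}.

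The measure $dV$ is radial in $\zeta$, so $|f(0)|^2$ is at most the $dV$-average of $|f|^2$ on $D_x(1/64)$. We can thus take $b=(Ck)^{m-1}$ with $C$ absolute. By unitary invariance we can take $a=n=\binom{k+m-1}{m-1}\ge\max(1,k/m)^{m-1}$. Then $b/a\le(C\min(m,k))^{m-1}$, and \eqref{bound} finishes the proof.
\end{proof}

We turn to Theorem \ref{real}. From now on the constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $M$, and on the order of a derivative when there is one. We need three known facts. The first is H\"ormander's local Weyl law \cite{Hor68}: uniformly in $x$,
\begin{equation}\label{weyl}
K_{E_\lambda}(x)=\gamma\lambda^m+O\big((1+\lambda)^{m-1}\big),\qquad\gamma=(2\pi)^{-m}\omega_m\Vol(M),
\end{equation}
where $\omega_m$ is the volume of the unit ball of $\R^m$. The others are the Bernstein inequality \cite{FM10,IO22} and the Plancherel--P\'olya inequality \cite{OCP13}: if $\lambda\ge1$, $f\in E_\lambda$ and $\Z$ is $\delta/\lambda$-separated, then
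\[
\|\nabla f\|_\infty\lesssim\lambda\|f\|_\infty,\qquad\sum_{z\in\Z}|f(z)|^2\le C_{M,\delta}\,\lambda^m\|f\|_2^2.
\]
Take $\delta$ small and $\Z$ maximal. Then the last two conditions in \eqref{sampling} hold on every subspace of $E_\lambda$, with $b\lesssim\lambda^m$. For the space of real functions in $E_\lambda$ we have $a\sim n\sim\lambda^m$, so \eqref{bound} proves Theorem \ref{real}(1).

For part (2) we may assume that $\lambda$ is large. We take $c=1/(64m+208)$ and
\[
S=\lfloor w^{1/(8m+26)}\rfloor,\qquad\kappa=\lfloor\sqrt S\rfloor,\qquad\ell=S^{-2m-5},\qquad R=S/\ell,\qquad W=w/S^2.
\]
Then $S$ is large, and
\begin{equation}\label{param}
S\ge\tfrac12(\log\lambda)^8,\qquad R^2S\le\lambda^{1/2},\qquad W\ge R^4.
\end{equation}
Write $E=E_{\lambda,w}$ and $n=\dim E$. We cut the window at the points $\tau_k=\lambda-w+kw/S$, $0\le k\le S$, and put
\[
E^{(k)}=\operatorname{span}\{\phi_j:\tau_{k-1}<\lambda_j<\tau_k\},\qquad n_k=\gamma(\tau_k^m-\tau_{k-1}^m).
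\]
By \eqref{weyl}, $n\sim w\lambda^{m-1}$ and
\begin{equation}\label{counts}
K_E=n+O(n/S),\quad\sum_{k=1}^Sn_k=n+O(n/S),\quad n_k\lesssim n/S,\quad\dim E^{(S)}\gtrsim n/S.
\end{equation}
We will construct waves in $E^{(k)}$ for $1<k<S$. All the frequencies involved are then at least $\tau_1\ge\lambda/S$.

Fix a finite atlas in which $dV$ is Lebesgue measure. Such charts are obtained by replacing the first coordinate by a primitive of the density. In them, $\{\xi\in\R^m:|\xi|_y\le1\}$ has volume $(2\pi)^m\gamma$, where $|\xi|_y$ is the length of $\xi$ as a covector at $y$. Fix also Lipschitz functions $\rho_i:M\to[0,1]$, each compactly supported in the $i$-th chart, with $\max_i\rho_i\equiv1$.

Let $\ell_1=(1+3/S)\ell$. By a cube we mean a set $Q=y+(0,\ell_1)^m$ in one of the charts, contained in the support of the corresponding $\rho_i$. Its core is $y+\ell[2/S,1+1/S]^m$. We use different cubes for different $k$, so that no point is often near a boundary.

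\begin{lemma}\label{cubes}
For $1<k<S$ there is a family $\Q_k$ of $N_k$ disjoint cubes, where $\kappa$ divides $N_k$ and $N_k\ell^m=1+O(1/S)$. The families can be chosen so that each $x\in M$ lies in the core of a cube of $\Q_k$ for all but $O(1)$ values of $k$.
\end{lemma}

\begin{proof}
By averaging over $t_k$, we can choose $t_k\in[\frac{k-1}{2S},\frac k{2S}]$ so that the set $Z_k=\{\min_i|\rho_i-t_k|\le S^{-2}\}$ has measure $O(1/S)$. Each point lies in $O(1)$ of the sets $Z_k$. For fixed $k$ the open sets
\[
\Omega_{k,i}=\{\rho_i>t_k,\ \rho_j<t_k\text{ for all }j<i\}
\]
are disjoint. Let $\Q_k$ consist, for all $i$, of the cubes of the $i$-th chart that are contained in $\Omega_{k,i}$ and have their corner $y$ in $\ell_1(\Zb+k/S)^m$.

If $x\notin Z_k$, then $x$ belongs to some $\Omega_{k,i}$. The $\rho_j$ vary by $O(\ell)<S^{-2}$ on a cell of the grid, so every cell of the $i$-th grid whose closure contains $x$ belongs to $\Q_k$. Thus $\Q_k$ covers $M\setminus Z_k$ up to a null set, which gives the estimate for $N_k$. Moreover such an $x$ lies in a core, unless one of its coordinates in the $i$-th chart is within $2\ell/S$ of $\ell_1(\Zb+k/S)$. For each chart and each coordinate this happens for $O(1)$ values of $k$.

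Finally we remove fewer than $\kappa$ cubes from each family, to make $N_k$ a multiple of $\kappa$. A cube meets $O(1)$ cubes of any family, and $N_k$ is much larger than $S\kappa$. So the removed cubes can be chosen, one after another, to be pairwise disjoint. Each point then gains at most one exceptional $k$.
\end{proof}

Fix a smooth $\vartheta:\R\to[0,\pi/2]$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$, and let
\[
\chi(u)=\prod_{j=1}^m\sin\vartheta(Su_j-1)\,\cos\vartheta(Su_j-S-1).
\]
This function is supported in $[1/S,1+2/S]^m$, and $\sum_{\nu\in\Zb^m}\chi(u+\nu)^2=1$. Hence
\begin{equation}\label{ortho}
\int\chi(u)^2e^{2\pi i\nu\cdot u}\,du=\delta_{\nu,0},\qquad\nu\in\Zb^m.
\end{equation}
For $Q\in\Q_k$ with corner $y$ we put $\chi_Q(x)=\chi((x-y)/\ell)$, which equals $1$ on the core. The frequencies attached to $Q$ are
\[
\Xi_Q=\{\xi\in(2\pi/\ell)\Zb^m:\tau_{k-1}+W\le|\xi|_y\le\tau_k-W\}.
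\]
The cells of this lattice have diameter $O(1/\ell)\le W$. Comparing volumes, and using $W\lambda^{m-1}\sim n/S^2$, we find that $\#\Xi_Q\lesssim(\ell\lambda)^m$ and that
\begin{equation}\label{lattice}
J_k:=\min_{Q\in\Q_k}\#\Xi_Q\ge\ell^m\big(n_k-O(n/S^2)\big).
\end{equation}

As in \cite{Hor68}, our phases solve the eikonal equation. With $r_0$ equal to half the injectivity radius, and $\xi^\sharp$ the tangent vector at $y$ dual to $\xi$, let
\[
\varphi_\xi(x)=|\xi|_y\Big(r_0-d\big(x,\exp_y(r_0\xi^\sharp/|\xi|_y)\big)\Big).
\]
For $x$ in a fixed neighborhood of $y$ and $\xi\ne0$, this is smooth in $(x,y,\xi)$ and homogeneous of degree one in $\xi$. It satisfies
\[
|\nabla\varphi_\xi|\equiv|\xi|_y,\qquad\varphi_\xi(y)=0,\qquad d\varphi_\xi(y)=\xi.
\]
A small change of the amplitude brings $\chi_Qe^{i\varphi_\xi}$ very close to $E^{(k)}$.

\begin{lemma}\label{waves}
For $Q\in\Q_k$ and $\xi\in\Xi_Q$ there are $\sigma_\xi\in C_c^\infty(Q)$ and $f_\xi\in E^{(k)}$ such that
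\[
|\sigma_\xi-\chi_Q|\lesssim\ell,\qquad|\partial^\alpha\sigma_\xi|\lesssim R^{|\alpha|},\qquad\|f_\xi-\sigma_\xi e^{i\varphi_\xi}\|_\infty\lesssim\lambda^{-3m}.
\]
\end{lemma}

\begin{proof}
Let $\mu=|\xi|_y$, $v=\chi_Qe^{i\varphi_\xi}$ and $A=(-\Delta-\mu^2)/(2\mu)$. Since $\mu\ge\lambda/S$, \eqref{param} gives $R^2/\mu\le\lambda^{-1/2}$. We use the Sobolev norm $\|f\|_{H^m}=\|(1-\Delta)^{m/2}f\|_2$. It controls the supremum norm and is preserved by $e^{itA}$, and $\|v\|_{H^m}\lesssim\lambda^m$.

Let $T$ be a sum of $S$ independent random variables, each uniform on $[-4/W,4/W]$. Then $|T|\le t_0:=4S/W$, and
\[
|\E e^{iT\eta}|=\Big|\frac{\sin(4\eta/W)}{4\eta/W}\Big|^S\le2^{-S}\qquad\text{for }|\eta|\ge W/2.
\]
If $\phi_j\notin E^{(k)}$, the eigenvalue of $A$ on $\phi_j$ has modulus at least $|\lambda_j-\mu|/2\ge W/2$. So the orthogonal projection $f_\xi$ of $\E e^{iTA}v$ onto $E^{(k)}$ satisfies
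\[
\|f_\xi-\E e^{iTA}v\|_{H^m}\lesssim2^{-S}\lambda^m\lesssim\lambda^{-3m}.
\]

We compute $e^{itA}v$ for $|t|\le t_0$ by the WKB method. For $\sigma\in C_c^\infty(Q)$,
\[
iA(\sigma e^{i\varphi_\xi})=\Big(\mathcal T\sigma-\frac i{2\mu}\Delta\sigma\Big)e^{i\varphi_\xi},\qquad\mathcal T=\frac1\mu\Big(\nabla\varphi_\xi\cdot\nabla+\frac12\Delta\varphi_\xi\Big).
\]
The coefficients of $\mathcal T$ are uniformly bounded with all their derivatives, and its vector field has length one. We solve along characteristics
\[
(\partial_t-\mathcal T)\sigma_0=0,\quad\sigma_0(0)=\chi_Q,\qquad(\partial_t-\mathcal T)\sigma_j=-\tfrac i2\Delta\sigma_{j-1},\quad\sigma_j(0)=0\quad(j\ge1).
\]
The $\sigma_j(t)$ are supported within distance $t_0\le4S/R^4$ of the support of $\chi_Q$. That support is at distance $\gtrsim1/R$ from $\partial Q$, so they stay in a compact subset of $Q$. By induction, $|\partial^\alpha\sigma_j|\lesssim R^{2j+|\alpha|}$ for $j<8m$.

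Put $\sigma(t)=\sum_{j<8m}\mu^{-j}\sigma_j(t)$. Then $|\partial^\alpha\sigma(t)|\lesssim R^{|\alpha|}$ and $|\sigma(t)-\chi_Q|\lesssim t_0R+R^2/\mu\lesssim\ell$. Also
\[
(\partial_t-iA)\big(\sigma(t)e^{i\varphi_\xi}\big)=\tfrac i2\mu^{-8m}(\Delta\sigma_{8m-1})e^{i\varphi_\xi},
\]
and the right side has $H^m$ norm $\lesssim\lambda^m(R^2/\mu)^{8m}\le\lambda^{-3m}$. By Duhamel's formula, $\|e^{itA}v-\sigma(t)e^{i\varphi_\xi}\|_{H^m}\lesssim\lambda^{-3m}$. We take $\sigma_\xi=\E\sigma(T)$.
\end{proof}

Next we orthonormalize with the inverse square root of the Gramian matrix, as in \cite{Shi15,MOC15}.

\begin{lemma}\label{system}
For $1<k<S$ there are orthonormal functions $h_{Q,j}\in E^{(k)}$, indexed by $Q\in\Q_k$ and $1\le j\le J_k$, such that
\[
|h_{Q,j}|=\ell^{-m/2}\big(\chi_Q+O(1/S)\big)\mathbf 1_Q+O(\lambda^{-m})\quad\text{on }M.
\]
\end{lemma}

\begin{proof}
Fix $Q$, and let $G$ be the Gramian matrix of the functions $\ell^{-m/2}\sigma_\xi e^{i\varphi_\xi}$, $\xi\in\Xi_Q$. In the integral that defines $G_{\xi\xi'}$ we put $x=y+\ell u$ and $\nu=\ell(\xi-\xi')/(2\pi)\in\Zb^m$. The phase becomes
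\[
\varphi_\xi-\varphi_{\xi'}=2\pi\nu\cdot u+\psi(u),\qquad\psi(0)=0,\quad d\psi(0)=0.
\]
By homogeneity, each $\partial_x^\alpha\varphi_\xi$ is Lipschitz in $\xi$. Hence $|\partial_u^\alpha\psi|\lesssim\ell|\nu|$ for $|\alpha|\ge2$, and then, by integration, for all $\alpha$. From \eqref{ortho} and Lemma \ref{waves} we get
\[
|G_{\xi\xi'}-\delta_{\xi\xi'}|\lesssim\ell(1+|\nu|).
\]
If $\nu\ne0$, the gradient of the phase has length at least $|\nu|$, and each $u$-derivative of the amplitude costs a factor $\ell R=S$. Integrating by parts $2m+3$ times, we get $|G_{\xi\xi'}|\lesssim(S/|\nu|)^{2m+3}$. The geometric mean of the two bounds is $O(S^{-1}|\nu|^{-m-1})$. Therefore $\|G-I\|_{\ell^\infty\to\ell^\infty}\lesssim1/S$, and by the binomial series the same holds for $G^{-1/2}-I$.

Applying $G^{-1/2}$ to our functions in each cube, we obtain orthonormal functions $h^0_{Q,\xi}$, supported in $Q$, with $|h^0_{Q,\xi}|=\ell^{-m/2}(\chi_Q+O(1/S))$ there. The same combinations of the $\ell^{-m/2}f_\xi$ are functions $h^1_{Q,\xi}\in E^{(k)}$ with $\|h^1_{Q,\xi}-h^0_{Q,\xi}\|_\infty\lesssim\ell^{-m/2}\lambda^{-3m}$.

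There are $O(\lambda^m)$ pairs $(Q,\xi)$, so the Gramian matrix $G_1$ of all the $h^1_{Q,\xi}$ satisfies $\|G_1-I\|_{\ell^\infty\to\ell^\infty}\lesssim\ell^{-m/2}\lambda^{-2m}$. Applying $G_1^{-1/2}$ makes them orthonormal and changes each of them by $O(\ell^{-m}\lambda^{-2m})=O(\lambda^{-m})$ in the supremum norm. We keep $J_k$ of them for each cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}(2)]
The functions of Lemma \ref{system}, for all $1<k<S$, form an orthonormal system in $E$. Let $F$ be its orthogonal complement in $E$, and let $r=\dim F$. Given $x\in M$, consider the values of $k$ for which $x$ lies in the core of a cube of $\Q_k$. Each contributes at least $(1-O(1/S))\ell^{-m}J_k$ to the sum of the $|h_{Q,j}(x)|^2$. By Lemma \ref{cubes}, \eqref{lattice} and \eqref{counts},
\[
K_F(x)=K_E(x)-\sum_k\sum_{Q\in\Q_k}\sum_{j\le J_k}|h_{Q,j}(x)|^2\lesssim n/S.
\]
Integrating, we get $r\lesssim n/S$. Also $r\gtrsim n/S$, because $F\supset E^{(S)}$. We apply \eqref{bound} to $F$, with $a\sim r$ and $b\lesssim\lambda^m$, and obtain an orthonormal basis $g_1,\dots,g_r$ of $F$ with
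\[
\|g_l\|_\infty\lesssim\sqrt{\log\lambda}.
\]

Now fix $k$ and $j\le J_k$. The cubes of $\Q_k$ are disjoint, $N_k\ell^m=1+O(1/S)$ and $1/\ell\le\lambda^{1/4}$. So Lemma \ref{system} gives
\[
\sum_{Q\in\Q_k}|h_{Q,j}|\le\sqrt{N_k}\,\big(1+O(1/S)\big).
\]
We split these $N_k$ functions into $\kappa$ classes of equal size, and apply to each class the unitary Fourier matrix of order $N_k/\kappa$. We then arrange the new functions in $N_k/\kappa$ groups $\{H_1,\dots,H_\kappa\}$, each with one function from every class. Each group satisfies
\[
|H_1|+\dots+|H_\kappa|\le\sqrt{\kappa/N_k}\sum_{Q\in\Q_k}|h_{Q,j}|\le\sqrt\kappa\,\big(1+O(1/S)\big).
\]
As $k$ and $j$ vary we get $(n-r)/\kappa$ groups. This number is at least $r$, since $r\lesssim n/S$ and $\kappa\le\sqrt S$. We add each $g_l$ to a different group, and apply to every group the unitary Fourier matrix of order $\kappa$ or $\kappa+1$. The result is an orthonormal basis $s_1,\dots,s_n$ of $E$. Since $\sqrt\kappa\sim w^{2c}$ and $\log\lambda\le w^c$,
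\[
\|s_i\|_\infty\le1+O(1/S)+O\Big(\sqrt{\frac{\log\lambda}\kappa}\Big)\le1+C_Mw^{-c}.\qedhere
\]
\end{proof}

\end{document}
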